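\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{example}[theo]{Example}
\newtheorem{rem}[theo]{Remark}

\DeclareMathOperator{\diverg}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spn}{span}
\DeclareMathOperator{\supp}{supp}
\newcommand{\T}{\mathbb{T}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\numberwithin{equation}{section}

\begin{document}

\title{Which fluid flows are limits of hard sphere motions?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that being a limit of Newtonian hard sphere motions does not select among the weak solutions of the compressible Euler equations. Let $d\geq 2$ and let the diameters $\eps_N$ satisfy $N\eps_N^d\to0$, at any rate. Then every evolution of a phase space distribution which conserves mass and momentum locally and energy globally is a limit of exact motions of $N$ elastic spheres of diameter $\eps_N$. In particular, every admissible weak solution of the Euler system for a monoatomic gas is obtained, with local equilibrium in the limit and without any assumption on regularity, entropy or the length of the time interval. The main step is the construction of three-body collisions whose translates can be packed with positive density. We also prove that the conservation laws are necessary when the momentum transferred across the spheres vanishes in the limit, so that the limits of such sequences are completely characterized.
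\end{abstract}

\section{Introduction}

In two or more space dimensions the equations of gas dynamics have far more weak solutions than a gas can be expected to display. A common proposal is to keep only those which arise as limits of a more fundamental model. This paper determines what this criterion yields when the model is Newton's dynamics of elastic hard spheres.

On the macroscopic side we consider the Euler system of a monoatomic ideal gas,
\begin{equation}\label{eq:euler}
\begin{aligned}
\partial_t\rho+\diverg(\rho u)&=0,\\
\partial_t(\rho u)+\diverg(\rho u\otimes u)+\nabla(\rho\theta)&=0,\\
\partial_te+\diverg((e+\rho\theta)u)&=0,\qquad e=\tfrac12\rho|u|^2+\tfrac d2\rho\theta,
\end{aligned}
\end{equation}
on $[0,T]\times\T^d$, where $d\geq2$ and $\rho,\theta\geq0$. We call $(\rho,u,\theta)$ an \emph{admissible weak solution} with finite energy data $(\rho_0,u_0,\theta_0)$ if it solves the first two equations with these data in the sense of distributions and
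\[
\int_{\T^d}e(t,x)\dd x\leq\int_{\T^d}e_0(x)\dd x\quad\text{for a.e. }t\in(0,T).
\]
This class contains all bounded weak solutions of \eqref{eq:euler}. Setting $\theta=\rho^{2/d}$, it also contains the energy admissible solutions of the isentropic system with exponent $1+2/d$. Convex integration produces infinitely many solutions from suitable data, even under entropy conditions, see \cite{DLS,Ch,FKKM}.

On the microscopic side we consider $N$ identical spheres of diameter $\eps$ on $\T^d$, with centers $x_i$, velocities $v_i$ and empirical measure
\[
f^N_t=\frac1N\sum_{i=1}^N\delta_{(x_i(t),v_i(t))}.
\]
The typical collision frequency is of order $N\eps^{d-1}$ and the volume fraction is of order $N\eps^d$. The Boltzmann equation is expected when $N\eps^{d-1}$ is fixed. The system \eqref{eq:euler} is expected when $N\eps^{d-1}\to\infty$ and $N\eps^d\to0$.

Relating the two descriptions is part of Hilbert's sixth problem, see Morrey \cite{Mo} for an early account. Lanford \cite{La} derived the Boltzmann equation for short times. Deng, Hani and Ma \cite{DHM1} extended this to the lifespan of a regular solution. In \cite{DHM2} they deduced that smooth solutions of \eqref{eq:euler} are limits of hard sphere motions, in a regime where the collision frequency grows at most like a power of $\log|\log\eps|$. Olla, Varadhan and Yau \cite{OVY} obtained smooth Euler flows at positive density, for a Hamiltonian system with added noise. All these results describe the typical behavior for random data.

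Much less is known about the set of \emph{all} possible limits, which is what a selection criterion refers to. The closest result we know is the large deviation lower bound of Bodineau, Gallagher, Saint-Raymond and Simonella \cite{BGSS}. It implies that solutions of certain biased Boltzmann equations are limits of hard sphere motions, for short times and with $N\eps^{d-1}$ fixed. We are not aware of a result which decides, for any of the solutions in \cite{DLS,Ch,FKKM}, whether it is such a limit. For the related question of generating measure-valued solutions \cite{DM} by weak solutions, both answers occur. This is always possible for incompressible flows \cite{SW}, whereas there are obstructions for compressible flows \cite{CFKW}.

The evident candidates for limits are the families $f_t$ of probability measures on $\T^d\times\R^d$ which satisfy
\begin{equation}\label{eq:cons}
\begin{aligned}
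\partial_t\int f_t(\mathrm dv)+\diverg\int v\,f_t(\mathrm dv)&=0,\\
\partial_t\int v\,f_t(\mathrm dv)+\diverg\Big(\int v\otimes v\,f_t(\mathrm dv)+R_t\Big)&=0,\\
\langle f_t,|v|^2\rangle+\tr R_t(\T^d)&=E.
\end{aligned}
\end{equation}
Here $E$ is a constant, and the positive semidefinite measure $R_t$ accounts for energy carried by a vanishing fraction of very fast spheres. We call such a pair $(f,R)$ a \emph{conservative solution}. Our first main result says that nothing more is required.

\begin{theo}\label{theo:main}
Let $d\geq2$ and $T>0$, and let $\eps_N>0$ satisfy $N\eps_N^d\to0$. Then every conservative solution on $[0,T]$, together with its initial datum, is generated by a sequence of motions of $N$ hard spheres of diameter $\eps_N$. The motions can be chosen such that their collisional transfer
\begin{equation}\label{eq:transfer}
\mathcal C_N:=\frac{\eps_N}{N}\sum_{i=1}^N\sum_{0<t<T}|v_i(t+)-v_i(t-)|
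\end{equation}
tends to zero.
\end{theo}

The precise definitions are given in Sections \ref{sect:prelim} and \ref{sect:solutions}. Conversely, every sequence of motions with bounded energy and $\mathcal C_N\to0$ has a subsequence which generates a conservative solution, see Theorem \ref{theo:necessary}. Thus \eqref{eq:cons} characterizes the limits of such sequences, and the answer is the same in every dilute scaling.

For our second main result let $M[\rho,u,\theta]$ be the local Maxwellian. This is the measure with spatial density $\rho$ whose velocity distribution at $x$ is Gaussian with mean $u(x)$ and covariance $\theta(x)\mathbb I$.

\begin{theo}\label{theo:euler}
Let $d,T,\eps_N$ be as in Theorem \ref{theo:main}, and let $(\rho,u,\theta)$ be an admissible weak solution of total mass one. Then there are motions of $N$ hard spheres of diameter $\eps_N$ such that
\[
f^N_0\rightharpoonup M[\rho_0,u_0,\theta_0],\qquad
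\langle f^N_0,\tfrac12|v|^2\rangle\to\int_{\T^d}e_0\dd x,\qquad
f^N_t\dd t\rightharpoonup M[\rho,u,\theta]\dd t.
\]
Moreover:
\begin{itemize}
\item If the solution conserves its total energy, then the empirical energy densities converge weakly to $e$.
\item If the solution and its data are bounded and all three equations in \eqref{eq:euler} hold with these data, then the motions can be chosen such that the empirical energy fluxes converge weakly to $(e+\rho\theta)u$.
\end{itemize}
\end{theo}

\begin{rem}
Theorem \ref{theo:euler} applies equally to smooth flows, to flows with shocks, to solutions obtained by convex integration, and to solutions which violate the entropy inequality. The statement is deterministic. The initial configurations are specially prepared, and we make no claim about typical ones. The conclusion is that a derivation of the entropy inequality, or of any other selection principle, must use more than Newton's laws, convergence of the initial distribution and energy, and local equilibrium of the limit.
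\end{rem}

\begin{rem}
The assumption $N\eps_N^d\to0$ is optimal in Theorem \ref{theo:main}. If $N\eps_N^d\geq\varphi>0$ along a subsequence, then the spatial density of any limit is bounded by $C/\varphi$, since the spheres do not overlap. This excludes many conservative solutions. On the other hand, the proof shows that a fixed positive volume fraction suffices to reach any prescribed accuracy.
\end{rem}

We now outline the proof. In the first step we approximate the given solution by a smooth one with finitely many velocities, which also conserves energy locally. Its source term is a superposition of binary collisions. In the second step we replace each binary collision by two scattering processes of three spheres, which we call \emph{junctions}, and sample a finite graph whose vertices are junctions. Positions and velocities fit only approximately along its edges. In the third step we make them fit exactly, by passing to a large finite part of an abelian covering of the graph. This gives a motion of a fixed number of spheres, for all small $\eps$. In the last step we superimpose up to $C^{-1}\eps^{-d}$ translates of this motion in space-time, in such a way that they never touch.

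The last step is the reason for using junctions. When $N\eps^{d-1}\to\infty$, each sphere has to travel arbitrarily many mean free paths without an unplanned collision. Two beams of positive density can pass through each other if they run in separate channels. The four beams leaving a surface of binary collisions do not have separate channels, because they meet at the collisions, and at least two of them lie on the same side of the surface. In a junction, any two beams on the same side run along lines that miss each other. This offset is enough to construct the channels, see Theorem \ref{theo:packing}.

\begin{rem}
Several ingredients have precedents. Programming hard spheres goes back to the billiard ball computer of Fredkin and Toffoli \cite{FT}. For a fixed number of particles, collision chains of points were thickened to hard sphere motions in \cite{Bo,FKM}. Disjoint channels in different directions are the basis of the Mikado flows of Daneri and Sz\'ekelyhidi \cite{DS}. Our channels are Bohr sets \cite{TV}, and the finite parts of coverings are F\o lner sets \cite{Fo}. The transport of energy by a few fast particles is familiar from moment closures \cite{Ju}. We prove everything we need from these constructions.
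\end{rem}

The paper is organized as follows. Section \ref{sect:prelim} contains the notation and two elementary lemmas. In Section \ref{sect:junctions} we construct junctions and prove the packing theorem. Conservative solutions and the networks which approximate them are defined in Section \ref{sect:solutions}. Theorems \ref{theo:main} and \ref{theo:euler} are proved in Section \ref{sect:proof}, and Section \ref{sect:example} illustrates them for a gas which is initially in equilibrium. Finally, Section \ref{sect:necessary} gives the converse of Theorem \ref{theo:main} and discusses the role of the collisional transfer.

\section{Preliminaries}\label{sect:prelim}

\subsection{Notation}
Throughout, $d\geq2$ and $\T^d=\R^d/\Z^d$. The standard basis of $\R^d$ is $\mathbf e_1,\dots,\mathbf e_d$ and $\mathbb I$ is the identity matrix. Two vectors are called \emph{parallel} if they are linearly dependent. In space-time $\R^{1+d}$ we write
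\[
U_v:=(1,v),\qquad B:=\{(0,x):|x|\leq1\}.
\]
Thus a particle of velocity $v$ moves in the direction $U_v$. The symbol $\rightharpoonup$ denotes convergence of finite measures against bounded continuous functions. We write $[v]$ for the basis element belonging to $v\in\R^d$ in the real vector space of finite formal linear combinations of velocities.

\subsection{Hard Sphere Motions}
A \emph{motion} of $N$ spheres of diameter $\eps$, on $\T^d$ or $\R^d$, consists of continuous, piecewise affine curves $x_1,\dots,x_N$ whose mutual distances are at least $\eps$. We require that there are finitely many contacts, that no sphere touches two others at the same time, and that velocities change only at contacts. At a contact $x_j-x_i=\eps\omega$ the incoming velocities satisfy $(v_i-v_j)\cdot\omega>0$, and the outgoing ones are
\[
v_i'=v_i-((v_i-v_j)\cdot\omega)\omega,\qquad v_j'=v_j+((v_i-v_j)\cdot\omega)\omega.
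\]
So a motion is a classical trajectory without singular collisions, and it is determined by its initial configuration.

Motions are mapped to motions by translations, by rotations, by the \emph{boosts} $(t,x)\mapsto(t,x+tv)$, by rescalings of time, and by the \emph{inversion} $(t,x)\mapsto(-t,-x)$. The inversion preserves velocities and exchanges incoming with outgoing. Dilating space-time by a factor multiplies the diameter by that factor.

\subsection{Lattice Collisions and Coverings of Graphs}
By a \emph{binary collision} we mean four velocities of the form
\begin{equation}\label{eq:binary}
v,\quad v_*,\quad v'=v+2w,\quad v_*'=v_*-2w,\qquad\text{where }w\neq0\text{ and }(v_*-v')\cdot w=0.
\end{equation}
Its \emph{balance} is $[v']+[v_*']-[v]-[v_*]$. The negative of a balance is the balance of the reverse collision. The following fact is well known from discrete velocity models, cf.~\cite{BC}.

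\begin{lem}\label{lem:span}
Let $Q=\sum_vQ_v[v]$ be a finite combination of velocities in $\Q^d$ with $\sum_vQ_v\,(1,v,|v|^2)=0$. Then $Q$ is a linear combination of balances of binary collisions in $\Q^d$.
\end{lem}

\begin{proof}
After scaling we may replace $\Q^d$ by $\Z^d$. By duality it suffices to show that a function $\psi\colon\Z^d\to\R$ which annihilates all balances is a combination of $1$, $v$ and $|v|^2$. The two diagonals of any rectangle form a binary collision. Unit squares show that the mixed second differences of $\psi$ vanish, so that $\psi(k)=\sum_i\psi_i(k_i)$. For $i\neq j$, the square with vertices $k\pm\mathbf e_i$, $k\pm\mathbf e_j$ shows that the second difference of $\psi_i$ at $k_i$ equals that of $\psi_j$ at $k_j$. Hence all these second differences equal one constant.
\end{proof}

The next lemma will remove small errors along the edges of a graph.

\begin{lem}\label{lem:unroll}
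Let $\mathcal E$ be a finite set, let $0<\delta<1$, and let $\tau_e\in\R^D$ satisfy $|\tau_e|\leq\delta$ for $e\in\mathcal E$. Put $K:=\{1,\dots,\lceil\delta^{-1/2}\rceil\}^{\mathcal E}$. Then there is a map $g\colon K\to\R^D$ such that
\[
s(k):=\sum_{e\in\mathcal E}k_e\tau_e-g(k)\quad\text{satisfies}\quad|s(k)|\leq\sqrt{D\delta},
\]
and such that all but a fraction $(D+1)\sqrt\delta$ of the pairs $(e,k)\in\mathcal E\times K$ are \emph{good}, in the sense that $k+1_e\in K$ and $g(k+1_e)=g(k)$. Here $1_e$ is the unit vector belonging to $e$.
\end{lem}

\begin{proof}
Let $\vartheta$ be uniformly distributed in $[0,1)^D$ and put $g(k):=\sqrt\delta\,\lfloor\delta^{-1/2}\sum_ek_e\tau_e+\vartheta\rfloor$, with the integer part taken in each coordinate. The bound on $s$ follows. The condition $k+1_e\in K$ fails for a fraction of at most $\sqrt\delta$ of the pairs. For any other pair, $g(k+1_e)\neq g(k)$ has probability at most $D\sqrt\delta$. So some value of $\vartheta$ works.
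\end{proof}

If $\mathcal E$ is the edge set of a directed graph, we define the \emph{unrolled graph} as follows. Its vertices are the pairs $(y,k)$, where $y$ is a vertex and $k\in K$. For each good pair $(e,k)$, with $e$ leading from $y$ to $y'$, it has an edge from $(y,k)$ to $(y',k+1_e)$. Along this edge
\begin{equation}\label{eq:unroll}
s(k+1_e)=s(k)+\tau_e.
\end{equation}

\section{A packing theorem for three-body collisions}\label{sect:junctions}

In this section we fix a unit vector $\xi\in\R^d$ and a number $c$, and put
\[
\Pi:=\{(t,x)\in\R^{1+d}:x\cdot\xi=ct\}.
\]
Consider a motion of three spheres of diameter one in $\R^d$, defined for all times, in which every sphere collides. Its world lines begin with three incoming half-lines and end with three outgoing ones. We call these half-lines the \emph{legs}. An outgoing leg of velocity $v$ \emph{points} in the direction $U_v$, and an incoming one in the direction $-U_v$. The motion is called a \emph{junction} if:
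\begin{itemize}
\item[(J1)] The six legs have different velocities, and none of these satisfies $v\cdot\xi=c$.
\item[(J2)] If two different legs point to the same side of $\Pi$, then the two free trajectories obtained by extending them to full lines have distance greater than one at all times.
\end{itemize}
We identify a junction with the union $J\subset\R^{1+d}$ of its world lines. Translations and the inversion map junctions to junctions. Rotations, boosts and rescalings of time preserve distances at equal times. Hence they map a junction to a junction, provided they do not change the sign of $v\cdot\xi-c$ for any leg.

A \emph{reaction} consists of three incoming and three outgoing velocities which satisfy (J1) and are limits of the leg velocities of a sequence of junctions. Its balance is $\sum_{\rm out}[v]-\sum_{\rm in}[v]$. By inversion, exchanging the two triples gives another reaction.

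We first show that reactions can imitate binary collisions.

\begin{lem}\label{lem:junction}
Suppose that all four velocities in \eqref{eq:binary} lie in the half-space $\{v\cdot\xi<c\}$ and that $w$ is not parallel to $\xi$. Then the balance of this binary collision is the sum of the balances of two reactions.
\end{lem}

\begin{proof}
Since $w$ and $\xi$ are independent, there is $v_0$ with $v_0\cdot\xi=c$ and $(v+w-v_0)\cdot w=0$. We pass to the frame moving with velocity $v_0$. There $c=0$ and
\[
v=z-w,\qquad v'=z+w,\qquad v_*=z_*+w,\qquad v_*'=z_*-w,
\]
where $z$ and $z_*$ are orthogonal to $w$. They are nonzero, because $z\cdot\xi<0$ and $z_*\cdot\xi<0$.

Let $\Sigma:=\{p:p\cdot(w-p)=0\}$ be the sphere with diameter $[0,w]$. The set
\[
\Sigma':=\{p\in\Sigma:\ p\cdot\xi>0>(w-p)\cdot\xi\}
\]
is open in $\Sigma$ and contains $\frac12(w+|w|\xi)$. A line through the origin meets $\Sigma$ in at most two points. Hence, excluding finitely many points at each choice, we find $p,q\in\Sigma'$ such that:
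\begin{itemize}
\item[(a)] None of $p$, $w-p$, $q$, $w-q$ is parallel to any of $z$, $z\pm2w$, $z_*$, $z_*\pm2w$.
\item[(b)] Neither $p$ nor $w-p$ is parallel to $q$ or to $w-q$.
\end{itemize}

\medskip\noindent
\textbf{Claim:} The incoming velocities $p,\ w-p,\ z-w$ and the outgoing velocities $-q,\ q-w,\ z+w$ form a reaction.

\medskip
We construct a motion of three spheres of small diameter $\eta$. Put
\[
\omega_1:=\frac p{|p|},\qquad\omega_3:=\frac q{|q|},\qquad w_\eta:=-w+\eta(\omega_3-\omega_1),\qquad\omega_2:=\frac{w-w_\eta}{|w-w_\eta|},
\]
and let $z_\eta$ be the projection of $z$ onto $\omega_2^\perp$. Then $z_\eta\to z$ as $\eta\to0$. For $|t|\leq1$, sphere 1 rests at the origin. Sphere 2 starts from $\eta\omega_1$ at time $-1$ and has velocity $w$ until time $0$. Then it has velocity $w_\eta$, and it reaches $\eta\omega_3$ at time $1$. Sphere 3 is at $w+\eta\omega_1+\eta\omega_2$ at time $0$. Its velocity is $w_\eta+z_\eta$ for all $t<0$ and $w+z_\eta$ for all $t>0$.

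At time $0$, spheres 2 and 3 then undergo an elastic collision with normal $\omega_2$. We continue spheres 1 and 2 to $|t|>1$ by elastic collisions at the times $\pm1$. This is possible because $w\cdot\omega_1=|p|>0$ and $w_\eta\cdot\omega_3\to-|q|<0$. Their incoming velocities are $p$ and $w-p$, and their outgoing velocities tend to $-q$ and $q-w$.

As $\eta\to0$, the three collisions converge to the corners $(-1,0)$, $(0,w)$, $(1,0)$ of a triangle in space-time. Consider two legs with limiting velocities $v_1,v_2$ at different corners, and let $\bar v$ be the velocity along the side joining these corners. If $v_1-\bar v$ and $v_2-\bar v$ are not parallel, then $U_{v_1},U_{v_2},U_{\bar v}$ are independent, so the two limiting lines are skew. The possible values are
\[
\begin{array}{c|c|c}
\bar v&v_1-\bar v&v_2-\bar v\\\hline
w&p-w,\ -p&z-2w,\ z\\
-w&z,\ z+2w&w-q,\ q\\
0&p,\ w-p&-q,\ q-w.
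\end{array}
\]
By (a) and (b), all twelve pairs are skew. So for small $\eta$ the corresponding free trajectories keep a distance which is bounded below independently of $\eta$. The two legs at one corner have different velocities and point to opposite sides of $\Pi$. At the first and last corner this holds because $p,q\in\Sigma'$. At the middle corner it holds because $(z\pm w)\cdot\xi<0$, with one leg incoming and the other outgoing.

It remains to exclude further contacts. Two spheres do not meet again as long as both move freely after, or before, their common collision. This settles the pair $1,2$ for all times and the pair $2,3$ for $|t|\leq1$. For $|t|\leq1$, the limiting position $(1+|t|)w+tz$ of sphere 3 stays away from sphere 1 at the origin. For $|t|\geq1$, sphere 3 and either of the others are on legs at different corners. Thus we have a motion for small $\eta$, and its dilation by $1/\eta$ is a junction. This proves the claim.

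\medskip
The claim also holds for $z_*$ in place of $z$. Reversing that reaction gives one with incoming velocities $-q,\ q-w,\ v_*$ and outgoing velocities $p,\ w-p,\ v_*'$. In the sum of the two balances the auxiliary velocities cancel.
\end{proof}

We now come to the packing theorem. Note that the spheres in two translates $\Gamma+s$ and $\Gamma+s'$ of a motion of diameter one stay at distance greater than one exactly if $s-s'\notin\Gamma-\Gamma+B$.

\begin{theo}\label{theo:packing}
Let $\mathcal F$ be a finite family consisting of junctions and of lines $\R U_v$ with $v\cdot\xi\neq c$. Then there is $\kappa>0$ with the following property. For every $L\geq1$ there is a set $A\subset\{s\in\Pi:|s|\leq L\}$ with at least $\kappa L^d$ elements such that
\[
s-s'\notin\Gamma-\Gamma+B\quad\text{for all }\Gamma\in\mathcal F\text{ and all distinct }s,s'\in A.
\]
\end{theo}

\begin{proof}
Each $\Gamma\in\mathcal F$ is the union of a compact set and finitely many half-lines transversal to $\Pi$. Split $\Gamma-\Gamma+B$ according to the two pieces which are subtracted. There are three cases.

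If at most one direction $U_v$ is involved, the resulting set stays at bounded distance from $\R U_v$. So it meets $\Pi$ in a bounded set.

Suppose next that two legs point in directions $U,U'$ on opposite sides of $\Pi$. For $a,b\geq0$, the distance of $aU-bU'$ from $\Pi$ is at least a positive multiple of $a+b$. Again the intersection with $\Pi$ is bounded.

In the remaining case two different legs point to the same side. If $o,o'$ are points on them, the resulting set is contained in
\[
F:=o-o'+B+\spn\{U,U'\}.
\]
By (J2) we have $0\notin F$. The image of $F$ in $\R^{1+d}/\spn\{U,U'\}$ is compact and convex, so it can be strictly separated from the origin. Hence there is a linear form $\lambda$ on $\R^{1+d}$ which maps $F$ into a compact subset of $(0,\frac12]$.

Altogether we find a number $D$, an integer $m\geq2$ and linear forms $\lambda_1,\dots,\lambda_l$ such that
\[
\Pi\cap\bigcup_{\Gamma\in\mathcal F}(\Gamma-\Gamma+B)\subset\{|s|\leq D\}\cup\bigcup_{j=1}^l\big\{\tfrac1m\leq\lambda_j(s)\leq\tfrac12\big\}.
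\]
Take a lattice of rank $d$ in $\Pi$ whose nonzero vectors are longer than $D$. It has at least $\kappa'L^d$ points of norm at most $L$, for some $\kappa'>0$ independent of $L$. Sort these points into $m^l$ classes according to the intervals $[\frac im,\frac{i+1}m)$ which contain the fractional parts of $\lambda_1(s),\dots,\lambda_l(s)$. Let $A$ be a largest class. For distinct $s,s'\in A$ we have $|s-s'|>D$, and each $\lambda_j(s-s')$ has distance less than $\frac1m$ from $\Z$. The assertion follows with $\kappa=\kappa'm^{-l}$.
\end{proof}

\section{Conservative Solutions and Networks}\label{sect:solutions}

For a measure $f$ on $\T^d\times\R^d$ with finite second moment, let $P(f):=\int v\otimes v\,f(\cdot,\mathrm dv)$. This is a matrix-valued measure on $\T^d$.

Let $f_0$ be a probability measure with $\langle f_0,|v|^2\rangle\leq E<\infty$. A \emph{conservative solution} with initial datum $f_0$ and energy $E$ consists of weakly measurable families of probability measures $f_t$ on $\T^d\times\R^d$ and of symmetric positive semidefinite measures $R_t$ on $\T^d$. Its \emph{stress} $S_t:=P(f_t)+R_t$ is required to satisfy $\tr S_t(\T^d)=E$ for a.e.~$t$, and
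\begin{align*}
\int_0^T\langle f_t,\partial_t\psi+v\cdot\nabla\psi\rangle\dd t+\langle f_0,\psi(0,\cdot)\rangle&=0,\\
\int_0^T\langle f_t,v\cdot\partial_t\phi\rangle+\langle S_t,\nabla\phi\rangle\dd t+\langle f_0,v\cdot\phi(0,\cdot)\rangle&=0
\end{align*}
for all $\psi\in C_c^\infty([0,T)\times\T^d)$ and $\phi\in C_c^\infty([0,T)\times\T^d,\R^d)$.

We call $(f_0,\ f_t\dd t,\ S_t\dd t)$ the \emph{profile} of the solution. The profile of a motion is $(f^N_0,\ f^N_t\dd t,\ P(f^N_t)\dd t)$. Profiles converge if their three components converge weakly. This convergence is metrizable, so we may pass to diagonal sequences. A sequence of motions \emph{generates} a conservative solution if the profiles converge. In that case also $\langle f^N_0,|v|^2\rangle\to E$.

A \emph{discrete solution} is a family of probability measures
\[
f_t=\sum_{v\in\mathcal V}a_v(t,x)\dd x\otimes\delta_v,
\]
where $\mathcal V\subset\Q^d$ is finite, the functions $a_v\geq0$ are smooth on $[0,T]\times\T^d$, and the sources $Q_v:=(\partial_t+v\cdot\nabla)a_v$ satisfy
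\begin{equation}\label{eq:discrete}
\sum_{v\in\mathcal V}Q_v\,(1,v,|v|^2)=0.
\end{equation}
It is a conservative solution with $R=0$.

Between discrete solutions and motions we place a finite object. Fix $\xi$ and $c$ as in Section \ref{sect:junctions}. A \emph{network} has finitely many vertices $y$, each carrying a position $X_y\in\R\times\T^d$ and a junction $J_y$. An edge $e$ joins an outgoing leg at a vertex $y$ to an incoming leg at another vertex $y'$, and it has a length $\ell_e>0$. Every leg belongs to at most one edge. In addition there may be finitely many \emph{free lines} in $\R\times\T^d$, whose velocities satisfy $v\cdot\xi\neq c$. We require:
\begin{itemize}
\item[(N1)] The two legs of an edge $e$ have the same velocity $v_e$, and $X_{y'}=X_y+\ell_eU_{v_e}$.
\item[(N2)] There are vectors $Y_y\in\R^{1+d}$ such that the two legs of every edge, regarded as legs of $J_y+Y_y$ and $J_{y'}+Y_{y'}$, lie on the same line.
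\end{itemize}
The \emph{tracks} of the network are the segments $X_y+[0,\ell_e]U_{v_e}$, the free lines, and one \emph{ray} for each leg which is not part of an edge. This ray starts from the position of the vertex and runs in the direction in which the leg points. Our last requirement is general position:
\begin{itemize}
\item[(N3)] Two different tracks meet only at the position of a vertex to which both are attached. No vertex has time coordinate zero.
\end{itemize}

We describe a track by its line $t\mapsto x+tv$ and its end times $t^-\leq t^+$. The values $\pm\infty$ are allowed and are treated as isolated points. The track is \emph{occupied} at time $t$ if $t^-\leq t<t^+$. Three tracks end and three begin at every vertex, so the number of occupied tracks is constant. Placing one particle on each of them defines the empirical measures, and thus the profile, of the network.

\section{Proof of the main results}\label{sect:proof}

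We split the proof into three propositions. They lead from conservative solutions to discrete solutions, then to networks, and finally to motions.

\begin{prop}\label{prop:one}
The profile of every conservative solution is a limit of profiles of discrete solutions.
\end{prop}

\begin{proof}
For $t<0$ let $f_t$ be the free transport of $f_0$, and put $R_t:=\frac1d(E-\langle f_0,|v|^2\rangle)\mathbb I\dd x$. Then \eqref{eq:cons} holds on $(-\infty,T)$. Let $\chi_h\geq0$ be a smooth mollifier supported in $\{h<t<2h,\ |x|<h\}$. The convolutions $\chi_h*f$ and $\chi_h*S$ in $(t,x)$ are defined on $[0,T]$. As $h\to0$ they converge to $f$ and $S$, and the value of $\chi_h*f$ at $t=0$ converges to $f_0$. So we may fix $h$ and approximate the mollified profile. Let $\eta>0$ be small. The constants below may depend on $h$.

\medskip\noindent
\textbf{Step 1: Finitely many velocities.}
On $(-2h,T)\times\T^d$ we approximate $f$ by its image under a Borel map $\R^d\to\Q^d$ of the velocity, which has finite range and is close to the identity in $L^2(f_t\dd t)$. Next write $R=H\tr R$, where $H$ is positive semidefinite of trace one. Approximate $H$ uniformly by $\sum_{l=1}^dz_l\otimes z_l$, with simple functions $z_l$ taking values in $\Q^d$. For a large integer $W$, add the mass $\tr R/(2W^2)$ at each of the velocities $\pm Wz_l$. The added measure has mass $O(W^{-2})$, no momentum, and stress close to $R$.

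We obtain a measure $\tilde f\geq0$ with finitely many rational velocities. We can arrange that its density, momentum and stress $P(\tilde f)$ differ from those of $(f,R)$ by at most $\eta$ in total variation, and that $\tilde f\rightharpoonup f$ as $\eta\to0$. Write $\chi_h*\tilde f=\sum_va_v\dd x\otimes\delta_v$. The $a_v$ are smooth, and by \eqref{eq:cons} their sources satisfy
\[
\sum_vQ_v=O(\eta),\qquad\sum_vvQ_v=O(\eta),\qquad\int_{\T^d}\sum_v|v|^2Q_v\dd x=O(\eta)
\]
uniformly.

\medskip\noindent
\textbf{Step 2: Local conservation of energy.}
Solving a Poisson equation at each time gives a smooth vector field $b$ with $\sum_v|v|^2Q_v+\diverg b=O(\eta)$. For a large integer $V$ and $i=1,\dots,d$, add the densities
\[
\frac{\|b\|_\infty\pm b_i}{2V^3}\quad\text{at the velocities }\pm V\mathbf e_i.
\]
They contribute exactly $b$ to the flux $\sum_v|v|^2v\,a_v$. Their contribution to the moments of order at most two is $O(1/V)$ in $C^1$. For large $V$ the whole left-hand side of \eqref{eq:discrete} is therefore $O(\eta)$.

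\medskip\noindent
\textbf{Step 3: Removing the error.}
The vectors $(1,v,|v|^2)$ with $v\in\{0,-\mathbf e_1,\mathbf e_1,\dots,\mathbf e_d\}$ form a basis of $\R^{d+2}$. Let $r_v=O(\eta)$ be the coordinates of the left-hand side of \eqref{eq:discrete} in this basis. For these velocities add to $a_v$ the solution of
\[
(\partial_t+v\cdot\nabla)\tilde a_v=-r_v,\qquad\tilde a_v(0,\cdot)=T\|r_v\|_\infty.
\]
It is smooth, nonnegative and $O(\eta)$. Now \eqref{eq:discrete} holds. Dividing by the total mass, which is constant and equal to $1+O(\eta)$, gives a discrete solution. As $\eta\to0$ its profile converges to the mollified one.
\end{proof}

\begin{prop}\label{prop:two}
For every discrete solution there are $\xi$, $c$ and a sequence of networks, with uniformly bounded track velocities, whose profiles converge to the profile of this solution.
\end{prop}

\begin{proof}
\textbf{Step 1: A measure on tracks.}
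Apply Lemma \ref{lem:span} to a basis of the space of combinations $\sum_{v\in\mathcal V}Q_v[v]$ which satisfy \eqref{eq:discrete}. It follows that $\sum_vQ_v(t,x)[v]$ is a combination of the balances of finitely many binary collisions in $\Q^d$, with continuous coefficients. Using the reverse collisions as well, we can take the coefficients nonnegative.

Choose $\xi$ not parallel to any nonzero rational vector. Choose $c$ larger than $v\cdot\xi$ for all velocities in $\mathcal V$ and in these collisions. By Lemma \ref{lem:junction} there are finitely many reactions, indexed by $i$, and continuous functions $b_i\geq0$ such that
\begin{equation}\label{eq:gainloss}
(\partial_t+v\cdot\nabla)a_v=G_v-L_v,\qquad G_v:=\sum_{i:\ v\text{ outgoing}}b_i,\qquad L_v:=\sum_{i:\ v\text{ incoming}}b_i.
\end{equation}
Here $a_v:=0$ for the finitely many velocities outside $\mathcal V$ which occur.

Fix $v$ and a line $x+tv$, and regard $a_v,G_v,L_v$ as functions of $t\in[0,T]$ along it. For $0<\lambda<a_v(0)+\int_0^TG_v$ put
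\[
t^-(\lambda):=\inf\Big\{t:a_v(0)+\int_0^tG_v\geq\lambda\Big\},\qquad t^+(\lambda):=\inf\Big\{t:\int_0^tL_v\geq\lambda\Big\},
\]
except that $t^-:=-\infty$ if $\lambda\leq a_v(0)$, and with $\inf\emptyset=+\infty$. By \eqref{eq:gainloss} and $a_v\geq0$ we have $t^-\leq t^+$, and the set $\{\lambda:t^-\leq t<t^+\}$ has measure $a_v(t)$. Integrating over $\lambda$ and $x$ and summing over $v$ gives a finite measure $\sigma$ on tracks. The tracks occupied at time $t$ have the distribution $f_t$. For the velocity $v$, the finite starting points have the space-time density $G_v$, and the finite end points have the density $L_v$.

In particular, the sets $\{t^\pm=t\}$ are $\sigma$-negligible for every $t$. It therefore suffices to find networks with bounded velocities for which a multiple of the counting measure on the tracks converges to $\sigma$.

\medskip\noindent
\textbf{Step 2: A graph with small errors.}
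Let $\delta>0$ be small. All constants below are independent of $\delta$. Mark each finite starting point with a reaction $i$ having $v$ as an outgoing velocity, chosen with probability $b_i/G_v$. Mark the finite end points in the same way, using $L_v$. Divide $[0,T]\times\T^d$ into finitely many cells $Z$ of diameter at most $\delta$. For each $i$ and $Z$, the track ends in $Z$ with mark $i$ have the same mass for all six velocities of the reaction, namely $\int_Zb_i$.

These equalities of masses are homogeneous linear equations with integer coefficients. Split the space of marked tracks into finitely many sets of diameter at most $\delta$, on each of which the velocity, the marks and the cells of the ends are constant. Move the mass of each set to one of its points. The equations remain valid, and we can approximate the positive weights by rational ones which still satisfy them. Let $n$ be a common denominator. We obtain a finite family of marked tracks, with repetitions, whose counting measure divided by $n$ converges to $\sigma$ as $\delta\to0$.

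For each $i$ and $Z$, arrange the ends into groups of six, with one end for each velocity. Each group is a vertex $y$, and we give it a position $P_y\in Z$. There are $O(n)$ vertices. A track with two finite ends becomes an edge of length $\ell_e:=t^+-t^-+\delta$. By (J1) it joins two different vertices. The other tracks become rays or free lines.

At each vertex choose a junction $J_y$ whose leg velocities are within $\delta$ of those of the reaction. Call the differences of two of its leg velocities its \emph{relative velocities}. After rotating the junctions slightly and independently, we may assume:
\begin{itemize}
\item[(G1)] No relative velocity is parallel to a nonzero integer vector.
\item[(G2)] If two vertices are joined by an edge, then no relative velocity at one of them is parallel to a relative velocity at the other.
\end{itemize}
Indeed, only a null set of rotations is excluded.

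\medskip\noindent
\textbf{Step 3: Matching the velocities.}
For an edge $e$ let $\tau_e=O(\delta)$ be the velocity of its outgoing leg minus that of its incoming leg. Apply Lemma \ref{lem:unroll} and pass to the unrolled graph. The vertex $(y,k)$ receives the position $P_y$ and the junction $J_y$ boosted by $s(k)=O(\sqrt\delta)$. For small $\delta$ this is a junction, since the finitely many reactions satisfy (J1). Edges keep their lengths. By \eqref{eq:unroll}, the two legs of every edge now have the same velocity.

We copy each free line $|K|$ times, and we turn all legs which have lost their edge into rays. There are $O(\sqrt\delta\,n|K|)$ such legs. Boosts do not change relative velocities, so (G1) and (G2) still hold. We use the previous notation for the new graph and replace $n$ by $n|K|$.

\medskip\noindent
\textbf{Step 4: Matching the positions.}
Choose representatives $P_y\in\R^{1+d}$. For an edge $e$ from $y$ to $y'$ there is $j_e\in\{0\}\times\Z^d$ such that
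\begin{equation}\label{eq:tau}
\tau_e:=P_y+\ell_eU_{v_e}-P_{y'}-j_e=O(\sqrt\delta).
\end{equation}
We unroll once more, with these vectors and with new $K$ and $g$. Rays and free lines are copied $|K|$ times. The vertex $(y,k)$ receives the junction $J_y$ and the position
\begin{equation}\label{eq:X}
X_{(y,k)}:=P_y+\sum_ek_e\tau_e-g(k)=P_y+O(\delta^{1/4}).
\end{equation}
Then (N1) follows from \eqref{eq:unroll} and \eqref{eq:tau}. Let $o_e$ be a point on the outgoing leg of $e$ in $J_y$ minus a point on its incoming leg in $J_{y'}$. Then (N2) holds with
\[
Y_{(y,k)}:=\sum_ek_eo_e.
\]
Call a leg \emph{loose} if it has lost its edge in this second unrolling. There are $O(\delta^{1/4}n|K|)$ loose legs. For the moment we attach no track to them, and we discard the vertices at which all six legs are loose.

We now keep $g$, the $j_e$ and the unrolled graph fixed, and vary the parameters $P_y$ and $\ell_e$ slightly and independently. The positions are still defined by \eqref{eq:tau} and \eqref{eq:X}, so (N1) and (N2) remain valid. We also translate the free lines slightly and independently.

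\medskip\noindent
\textbf{Claim:} For almost all values of the parameters, the tracks constructed so far satisfy (N3).

\medskip
The vertex times are nonconstant affine functions of the parameters, so they are almost surely nonzero. Since $d\geq2$, almost every translate of a free line misses the other tracks. By (G1), two tracks attached to a common vertex meet only there.

Consider two legs $\alpha,\alpha'$ which are not loose, at different vertices $(y,k)$ and $(y',k')$. Their directions span a subspace $W\subset\R^{1+d}$ of dimension at most two, hence a proper subspace. Their lines can only meet if
\[
X_{(y,k)}-X_{(y',k')}\in W+\{0\}\times\Z^d.
\]
The left-hand side is an affine function of the parameters. So this happens only on a null set, unless the linear part of this function takes all its values in $W$. Assume that it does, and put $\gamma:=k-k'$. We show that the tracks of $\alpha$ and $\alpha'$ then have a common vertex.

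The coefficients of the $\ell_e$ show that $U_{v_e}\in W$ for all $e\in\supp\gamma$. The coefficient of each vector parameter $P$ is a scalar, and it must vanish because $W$ is proper. This means
\begin{equation}\label{eq:flow}
\sum_e\gamma_e\big(1_{\mathrm{head}(e)}-1_{\mathrm{tail}(e)}\big)=1_y-1_{y'}.
\end{equation}
So $\gamma$ is a unit flow from $y'$ to $y$ in the graph of Step 3. It is nonzero, since $(y,k)\neq(y',k')$.

All differences of velocities whose directions lie in $W$ are parallel. By (G2), every $e\in\supp\gamma$ therefore has an endpoint at which its leg is the only one with direction in $W$. Call such an endpoint \emph{terminal}. No other edge of $\supp\gamma$ is attached to it. By \eqref{eq:flow}, it must be $y$ or $y'$, and moreover $y\neq y'$ and $|\gamma_e|=1$. Since the directions of $\alpha$ and $\alpha'$ lie in $W$, the leg of $e$ at the terminal endpoint is the one from which $\alpha$, respectively $\alpha'$, was copied. In particular $\supp\gamma$ has at most two edges.

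If it has one edge, then by \eqref{eq:flow} this edge joins $y$ and $y'$. As $k-k'=\gamma$ and neither leg is loose, one of the two tracks joins $(y,k)$ and $(y',k')$. If it has two edges, then their terminal endpoints are $y$ and $y'$, and by \eqref{eq:flow} their other endpoints coincide. They form a path from $y'$ to $y$ with flow $\gamma$. Its lift starting from $(y',k')$ ends at $(y,k)$ and consists of the tracks of $\alpha'$ and $\alpha$. In both cases the tracks have a common vertex, which proves the claim.

\medskip\noindent
\textbf{Step 5: The loose legs.}
Every vertex carries a track, so by the claim no vertex lies on a track which is not attached to it. Hence we can extend each loose leg to an edge so short that (N3) still holds. Its other end is a new vertex.

Consider a loose leg of velocity $v$ belonging to the junction $J$. The inversion of $J$ has a leg of velocity $v$ of the opposite kind. We attach this junction to the new vertex, after applying a small rotation $O$ and a small rescaling of time in the frame moving with velocity $v$. Its other five legs become rays. Their velocities are $v+\lambda O(v'-v)$, where $\lambda$ is close to $1$ and $v'$ runs through the other leg velocities of $J$. If $(\lambda,O)$ has an absolutely continuous law, then so has each of these five velocities.

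The velocities with which a ray from a given point hits a given track, not containing that point, lie in a countable union of lines. This is a null set. The same is true for the velocities with which the ray returns to a line through its starting point. Treating the new vertices one after the other, we can therefore choose $(\lambda,O)$ such that (G1) and (N3) hold. Each new vertex lies on a single edge, so its vector $Y$ can be chosen to satisfy (N2).

We have constructed a network, and its velocities are bounded independently of $\delta$. Apart from $O(\delta^{1/4}n|K|)$ exceptions on either side, its tracks correspond to the copies of the tracks of Step 2, and they differ from these by $O(\delta^{1/4})$. Hence their counting measure divided by $n|K|$ converges to $\sigma$ as $\delta\to0$.
\end{proof}

In the final step we turn a network into a motion with a prescribed number of spheres and a prescribed diameter.

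\begin{prop}\label{prop:three}
Let a network and a neighborhood of its profile be given. Then there are $\varphi_0>0$, $N_0$ and $C$ such that, whenever $N\geq N_0$ and $0<N\eps^d\leq\varphi_0$, this neighborhood contains the profile of a motion of $N$ spheres of diameter $\eps$. Its collisional transfer is at most $C\eps$, and its speeds are at most $\sqrt3$ times the largest speed of a track.
\end{prop}

\begin{proof}
Let $n$ be the number of occupied tracks. We add $n$ \emph{spare} free lines, with the velocity of one of the tracks, in such a way that (N3) is preserved. They will only be used to adjust the number of spheres.

At each vertex we place the junction $X_y+\eps(J_y+Y_y)$, which has diameter $\eps$. By (N1) and (N2), the two legs of every edge lie on the same line. For small $\eps$ we can therefore join them along this line. Together with the remaining legs and the free lines this gives a system $\Gamma_\eps$ of world lines. It obeys the collision law and stays within $O(\eps)$ of the tracks.

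Choose $r_0>0$ so small that the balls of radius $2r_0$ around the vertices are embedded and disjoint, and that each of them meets the tracks only in the initial pieces of the six tracks attached to its center. By (N3) and compactness, the following holds for all small $r\in(0,1)$ and then for all small $\eps$. If two points of $\Gamma_\eps$ have times in $[-1,T+1]$ and distance at most $3r$, then they lie, in local coordinates, on the same junction $X_y+\eps(J_y+Y_y)$ or on the same straight piece. In particular, $\Gamma_\eps$ is a motion on $[-1,T+1]$.

Apply Theorem \ref{theo:packing} to the junctions of the network and to the directions of its tracks, with $L=r/\eps$. Consider the translates
\[
\Gamma_\eps+\eps s,\qquad s\in A.
\]
Suppose that spheres from the translates belonging to $s\neq s'$ have distance at most $\eps$ at a time in $[0,T]$. The corresponding points of $\Gamma_\eps$ have distance at most $2r+\eps\leq3r$, so they lie on the same junction or straight piece. Rescaling by $1/\eps$ gives $s-s'\in\Gamma-\Gamma+B$ for some $\Gamma\in\mathcal F$, a contradiction. Hence any collection of these translates forms a motion on $[0,T]$.

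Put $\varphi_0:=\kappa r^d$. If $N\eps^d\leq\varphi_0$, then $|A|\geq N$, and $\eps$ is as small as we wish once $N$ is large. Take $\lfloor N/n\rfloor$ translates and delete all spheres on spare lines except for $N-n\lfloor N/n\rfloor$ of them. This is a motion of exactly $N$ spheres.

The bound on the speeds follows from conservation of energy in each junction. The number of collisions of a sphere is bounded in terms of the network, which gives the bound on the collisional transfer. Finally, consider a time which is not within $r+O(\eps)$ of a vertex time. For small $r$ and $\eps$ this includes $t=0$. At such a time each translate has the same velocities as the network, and its positions differ by $O(r+\eps)$. So the profile lies in the given neighborhood if $r$ is small and $N_0$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Propositions \ref{prop:one} and \ref{prop:two}, for every $j$ there is a network whose profile has distance less than $1/j$ from the given one. Proposition \ref{prop:three}, applied to the ball of radius $1/j$, yields constants $\varphi_j,N_j,C_j$. Since $N\eps_N^d\to0$, we can choose $j=j(N)\to\infty$ so slowly that
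\[
N\geq N_j,\qquad N\eps_N^d\leq\varphi_j,\qquad C_j\eps_N\leq1/j
\]
for all large $N$. The corresponding motions have the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:euler}]
Put $f_t:=M[\rho,u,\theta](t)$ and
\[
E:=2\int_{\T^d}e_0\dd x,\qquad R_t:=\frac1d\Big(E-2\int_{\T^d}e(t,x')\dd x'\Big)\mathbb I\dd x.
\]
We have $P(f_t)=(\rho u\otimes u+\rho\theta\,\mathbb I)\dd x$. The measure $R_t$ is divergence-free, and it is positive semidefinite by admissibility. So $(f,R)$ is a conservative solution, and Theorem \ref{theo:main} gives the three convergences. If the total energy is conserved, then $R=0$, and the energy densities converge because they are half the traces of the stresses.

For the last assertion note that $\frac12\int|v|^2v\,f_t(\mathrm dv)=(e+\rho\theta)u$. So $f$ conserves energy locally, and so does its extension to negative times. In Step 1 of the proof of Proposition \ref{prop:one} we now choose the velocity map close to the identity in $L^3$. Then $\sum_v|v|^2Q_v=O(\eta)$, so Step 2 can be omitted, and the third moments of the discrete solutions converge as well. In Propositions \ref{prop:two} and \ref{prop:three} the speeds are bounded in terms of the discrete solution. Hence the third moments can be included in the diagonal argument.
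\end{proof}

\section{The case of a gas starting from equilibrium}\label{sect:example}

For a gas at rest with constant density and temperature, the Boltzmann equation and the Euler equations predict that nothing happens. We give two other evolutions which Theorem \ref{theo:main} provides from the same state. In both, $f_0=M[1,0,1]$, $E=d$ and $R=0$, so no energy is hidden in the initial data or lost in the limit.

\begin{example}
Let $g_t$ be any measurable family of probability measures on $\R^d$ with mean zero and second moment $d$. Then $f_t=\mathrm dx\otimes g_t$ is a conservative solution. Hence the velocity distribution can follow an arbitrary path at fixed momentum and energy, however large the typical collision frequency $N\eps_N^{d-1}$ is.
\end{example}

\begin{example}
Put
\[
\alpha(t):=\sqrt{2d}\,\tanh\frac t{\sqrt{2d}},\qquad\theta(t):=\alpha'(t)=1-\frac{\alpha(t)^2}{2d}.
\]
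Let $f_t$ have spatial density one, and let it be Gaussian in $v$ with mean and covariance
\[
u=\alpha\sin(2\pi x_2)\,\mathbf e_1,\qquad\Theta=\theta\Big(\mathbb I+\frac{\cos(2\pi x_2)}{2\pi}(\mathbf e_1\otimes\mathbf e_2+\mathbf e_2\otimes\mathbf e_1)\Big).
\]
The matrix $\Theta$ is positive definite. We have $\diverg u=0$, $\diverg(u\otimes u)=0$ and $\partial_tu+\diverg\Theta=0$. Moreover $\langle f_t,|v|^2\rangle=\frac12\alpha^2+d\theta=d$. So $f$ is a conservative solution on every interval $[0,T]$, and it is generated by hard sphere motions. Since $\theta(t)\to0$ as $t\to\infty$, these motions convert an arbitrarily large part of their heat into a macroscopic shear flow.
\end{example}

\section{Necessary Conditions}\label{sect:necessary}

We finish with the converse of Theorem \ref{theo:main}. It rests on the classical momentum balance for hard spheres, in which each collision moves momentum across a distance $\eps$, cf.~\cite{Se}.

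\begin{theo}\label{theo:necessary}
Consider a sequence of motions on $[0,T]$ such that $\langle f^N_0,|v|^2\rangle$ is bounded and $\mathcal C_N\to0$. Then a subsequence generates a conservative solution.
\end{theo}

\begin{proof}
The energy $E_N=\langle f^N_t,|v|^2\rangle$ does not depend on $t$. By tightness we may assume that $E_N\to E$ and that the three components of the profiles converge. The time marginals of $f^N_t\dd t$ and $\tr P(f^N_t)\dd t$ are $\mathrm dt$ and $E_N\dd t$. So the limit has the form $(f_0,\ f_t\dd t,\ S_t\dd t)$, with probability measures $f_t$ and $\tr S_t(\T^d)=E$. By lower semicontinuity, $\langle f_0,|v|^2\rangle\leq E$ and $R_t:=S_t-P(f_t)$ is positive semidefinite. The first moments in $v$ converge because the second moments are bounded.

Every motion satisfies the weak form of the mass balance exactly. In the weak form of the momentum balance, a collision of the spheres $i$ and $j$ produces an error of size
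\[
\frac1N\big|(v_i'-v_i)\cdot(\phi(t,x_i)-\phi(t,x_j))\big|\leq\frac{\eps_N}N\,\|\nabla\phi\|_\infty\,|v_i'-v_i|.
\]
The sum of these errors is at most $\|\nabla\phi\|_\infty\,\mathcal C_N$, which tends to zero.
\end{proof}

\begin{rem}
If the spheres collide at the typical frequency $N\eps^{d-1}$, then $\mathcal C_N$ is of order $N\eps^d$. So the assumption $\mathcal C_N\to0$ is natural for a dilute gas. It cannot be omitted, however, because the spheres may concentrate on a line.

To see this, let $\eps=1/(4N)$. Perturb the affine functions $t\mapsto\frac{j}{4NT}(t-\frac T2)$, $j=1,\dots,N$, by constants of size $O(N^{-2})$, so that no three of them agree at any time. Let $y_1(t)\leq\dots\leq y_N(t)$ be their increasing rearrangement. Then $x_j:=(y_j+j\eps)\mathbf e_1$ is a motion with bounded speeds, and $N\eps^d\to0$. In the limit, the sphere with $j/N=\zeta$ is at $\frac\zeta4\mathbf e_1$ at time $T/2$, and its velocity jumps there from $\frac{1-\zeta}{4T}\mathbf e_1$ to $\frac\zeta{4T}\mathbf e_1$. The momentum of a conservative solution is weakly continuous in time, so this limit is not conservative.

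Theorems \ref{theo:main} and \ref{theo:necessary} thus give a complete description of the limits with vanishing volume fraction and vanishing collisional transfer. They leave open which further limits are produced by such chains of spheres, and which limits occur at a fixed positive volume fraction.
\end{rem}

\end{document}
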